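\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}

\title{Morse Homotopy and Formality in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Using cyclic homology and Steenrod operations, we obtain an obstruction to the formality of cochain algebras in characteristic $p$. We show that a closed oriented surface of genus at least two is not formal over any field of positive characteristic, and that its cochain algebra has no cyclic $A_\infty$-model over such a field or over the integers. The same obstruction applies to every pro-$p$ group of finite cohomological dimension whose centralizers have smaller dimension. A companion argument shows that the configuration space of four or more points in the plane is not formal at any prime.
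\end{abstract}

\section{Introduction}

A flow graph is a map from a graph to a manifold which, along each edge, follows a vector field assigned to that edge. Counts of flow trees give K. Fukaya's $A_\infty$-structure on the Morse complex (\cite{Fu1}), and counts for graphs with symmetries give Steenrod operations (\cite{BeCo}, \cite{CoNo}). V. Fromm (\cite{Fr}) added a ribbon structure to the graph. After choosing generic vector fields edge by edge and forgetting the map, he turned spaces of flow graphs into cycles in the moduli spaces of bordered Riemann surfaces. His coefficients have characteristic zero. In that setting, operations of the same form also arise from cyclic $A_\infty$-algebras, by a construction of M. Kontsevich (\cite{Ko}).

In this paper we work in characteristic $p$. The moduli space of disks with $p$ unlabelled boundary points is an orbifold with the cohomology of the group $\Z/p$. Flow graphs give non-zero classes in this cohomology in degrees where a cyclic $A_\infty$-algebra gives none. This discrepancy suggests an algebraic obstruction, which we use to answer two questions about cochain algebras.

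A differential graded algebra is {\it formal} if it is quasi-isomorphic, as an associative algebra, to its cohomology. A {\it cyclic model} is a quasi-isomorphic $A_\infty$-algebra with a pairing which is perfect on cohomology and for which all the operations are cyclically symmetric (Definition \ref{DefCyclic}). In characteristic zero, compact K\"ahler manifolds are formal (\cite{DGMS}), and every closed oriented manifold has a cyclic model (\cite{KoSo}, \cite{Fu2}; see also \cite{LaSt}). The proofs use characteristic zero in an essential way, and they leave the following questions.
\begin{itemize}
\item Is a compact K\"ahler manifold formal over $\F_p$ for all but finitely many $p$? In particular, is a Riemann surface?
\item Does every closed oriented manifold have a cyclic model over $\Z$, or over $\F_p$? In particular, can Morse homotopy be made cyclically symmetric with these coefficients?
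\end{itemize}
Both answers are negative, and a surface of genus two is a counterexample at every prime. We state the result for pro-$p$ groups, with $C^*(G;K)$ denoting the locally constant cochains.

\begin{theorem}\label{ThMain}
Let $K$ be a field of characteristic $p>0$ and let $G$ be a pro-$p$ group of finite cohomological dimension $d\geq 2$. Suppose that the centralizer of every element $g\neq 1$ has cohomological dimension less than $d$. Then:
\begin{enumerate}
\item $C^*(G;K)$ is not formal.
\item $C^*(G;K)$ has no cyclic model.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{CorMain}
Let $K$ be a field of characteristic $p>0$. The following have cochain algebras over $K$ which are not formal and have no cyclic model:
\begin{enumerate}
\item every pro-$p$ Poincar\'e duality group of dimension at least two in which no element $g\neq1$ has an open centralizer;
\item every Demushkin group of rank at least three;
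\item every closed oriented surface $\Sigma$ of genus at least two;
\item the mapping torus of every orientation-preserving diffeomorphism of such a surface which acts trivially on $H_1(\Sigma;\F_p)$ and with infinite order on $H_1(\Sigma;\Z)$.
\end{enumerate}
\end{corollary}

Reducing modulo $p$, we see that $C^*(\Sigma;\Z)$ is not formal and has no cyclic model on a complex of free abelian groups. The Morse $A_\infty$-algebra is quasi-isomorphic to the singular cochains (\cite{Ab}). Hence no choice of Morse function and vector fields on $\Sigma$ makes it cyclic over $\Z$ or over $\F_p$.

The proof goes as follows. To a cocycle $x$ of degree $n$ in an $A_\infty$-algebra we associate two classes of degree $n$ in cyclic homology. The first, $\iota(x)$, is given by $x$ itself. The second, $\kappa(x)$, is obtained by placing $x$ at all $p$ marked points of a disk. It involves only the associative structure, because a ribbon structure allows only cyclic permutations of the marked points. A cyclic pairing always vanishes on $\kappa(x)$ (Section \ref{SubSecCyc}). For the cochains of a space, a classical property of Steenrod operations, which we check by a count of flow graphs, shows that $\kappa(x)$ is non-zero (Section \ref{SubSecFlow}). Under the hypothesis of Theorem \ref{ThMain}, cyclic homology in degree $d$ is so small that $\kappa(x)$ must be a non-zero multiple of $\iota(x)$ (Section \ref{SubSecGroups}). This is incompatible both with formality and with a cyclic pairing.

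We now describe the relation to earlier results. T. Ekedahl (\cite{Ek}) constructed smooth projective varieties with non-zero Massey products modulo $p$, the variety depending on $p$. J. Cirici and G. Horel (\cite{CiHo}) proved, for certain varieties, formality modulo $p$ in a range which grows with $p$. L. Positselski (\cite{Po}) found non-formal examples among the Galois groups of local fields. A. P\'al and G. Quick (\cite{PaQu}) studied the first obstruction to formality for Demushkin groups, and it vanishes for surface groups. To our knowledge, the formality of surfaces had not been decided at any prime. Concerning the second question, L. Menichi (\cite{Me}) showed that the strict Frobenius algebra $H^*(S^2;\F_2)$ does not give the correct Batalin--Vilkovisky operator in string topology. Proposition \ref{PropAll} shows that a related discrepancy occurs for every closed oriented manifold and every prime. We do not know whether every simply connected closed manifold has some cyclic model over $\F_p$.

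Several ingredients are borrowed. The class $\kappa(x)$ is an elementary instance of D. Kaledin's non-commutative Cartier map (\cite{Ka}). The map $\theta$ of Lemma \ref{LemmaTheta} is a version of J. Jones' map to the free loop space (\cite{Jo}), restricted to constant loops. The count in Proposition \ref{PropCount} is the flow graph form, in the spirit of \cite{BeCo} and \cite{CoNo}, of the classical identity $P^0=\mathrm{id}$.

The top degree is not the only place where the associative structure remembers the Frobenius. We finish with an example in degree one, where a direct argument replaces the count of flow graphs.

\begin{theorem}\label{ThConf}
For $n\geq4$, the space $\mathrm{Conf}_n(\C)$ of ordered configurations of $n$ points in the plane is not formal over any field of positive characteristic.
\end{theorem}

This was proved for $p=2$ by P. Salvatore (\cite{Sa}). As far as we know, the case of odd primes was open.

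Throughout, $K$ is a field of characteristic $p$ and cochains are normalized. All $A_\infty$-algebras have unital cohomology. We use the standard fact that quasi-isomorphic $A_\infty$-algebras over a field are connected by a single $A_\infty$-quasi-isomorphism, in either direction.

\section{Ribbon Trees and Cyclic Homology}

In this Section we define the classes $\iota(x)$ and $\kappa(x)$. We evaluate them first against a cyclic pairing and then by means of flow graphs.

\subsection{The Cyclic Bicomplex}\label{SubSecCyc}

Let $A$ be an $A_\infty$-algebra. Put $V=A[1]$ and write $b_j\colon V^{\otimes j}\to V$ for the operations, which have degree one. On $T=\bigoplus_{\ell\geq1}V^{\otimes\ell}$ we have the bar differential $b'$ and the Hochschild differential $b$. We also have the cyclic permutation $t$, taken with the Koszul sign, and the operator $N=1+t+\dots+t^{\ell-1}$ on words of length $\ell$. They satisfy $b(1-t)=(1-t)b'$ and $Nb=b'N$. Define
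\begin{equation}
CP(A)=\bigoplus_{c\in\Z}Te_c,\qquad
\partial(we_c)=\begin{cases}\ \ \,(bw)e_c+(Nw)e_{c-1},& c\text{ even},\\ -(b'w)e_c+((1-t)w)e_{c-1},& c\text{ odd}.\end{cases}
\end{equation}
We call $Te_c$ the {\it column} $c$. The degree of $(a_1\otimes\dots\otimes a_\ell)e_c$ is $|a_1|+\dots+|a_\ell|-\ell+1-c$, so that $\partial$ has degree one.

The words of length at most $\ell$ form a subcomplex $F_\ell$, and we call $F_\ell/F_{\ell-1}$ the {\it row} $\ell$. This row is the Tate complex of the group $\Z/\ell$, which is the isotropy group of the most symmetric disk with $\ell$ boundary marked points. Write $\partial=\partial_0+\delta$, where $\partial_0$ preserves the length and $\delta$ decreases it.

Let $CC(A)$ be the quotient of $CP(A)$ by the columns $c<0$, and $CC^+(A)$ the quotient by the columns $c<-1$. We denote the cohomology of $CC(A)$ in degree $n$ by $HC(A)^n$, and that of the column $0$ by $HH(A)^n$. These are cyclic and Hochschild homology, graded cohomologically.

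We use two standard facts, which hold in every characteristic (\cite{Qu}, \cite{GeJo}).
\begin{itemize}
\item The odd columns are acyclic. In particular, $CC^+(A)\to CC(A)$ is a quasi-isomorphism.
\item An $A_\infty$-morphism $f$ induces a chain map $f_*$ of the complexes $CP$. It preserves each column and each $F_\ell$, and it is given by $f_1^{\otimes\ell}$ on the row $\ell$. If $f$ is a quasi-isomorphism, then $f_*$ induces isomorphisms on $HH$ and $HC$.
\end{itemize}

\begin{lemma}\label{LemmaSection}
The complex $F_{p-1}$ is acyclic. The projection $F_p\to F_p/F_{p-1}$ has a section $s$ which is a chain map and sends the column $c$ into the sum of the columns $\geq c$.
\end{lemma}
\begin{proof}
For $\ell<p$, choose a polynomial $q$ over $\F_p$ with $1-N/\ell=(1-t)q(t)$ on words of length $\ell$. On such words put
\[
h(we_c)=(q(t)w)e_{c+1}\ \text{ for even }c,\qquad h(we_c)=\ell^{-1}we_{c+1}\ \text{ for odd }c.
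\]
Then $\partial_0h+h\partial_0=1$. The chain map $\partial h+h\partial=1+\delta h+h\delta$ of $F_{p-1}$ is invertible, since $\delta h+h\delta$ decreases the length. Thus $\eta=h(1+\delta h+h\delta)^{-1}$ satisfies $\partial\eta+\eta\partial=1$, and $\eta$ increases the column index.

For $w$ of length $p$, put $s(w)=w-\eta\delta w$. Using $\partial\delta w=-\delta\partial_0w$, we find
\[
\partial s(w)=\partial_0w+\delta w-(1-\eta\partial)\delta w=\partial_0w-\eta\delta\partial_0w=s(\partial_0w).\qedhere
\]
\end{proof}

Let $x\in A$ be a cocycle of degree $n\geq1$. The word $x^{\otimes p}$ is fixed by $t$, because the Koszul sign is a $(p-1)$-st power of $\pm1$. It is therefore annihilated by $1-t$ and by $N$, and it defines a cycle of the row $p$ in every column.

\begin{definition}
We define $\iota(x),\kappa(x)\in HC(A)^n$ as the classes of the cycles
\begin{equation}
xe_0\qquad\text{and}\qquad s\big(x^{\otimes p}e_{(p-1)(n-1)}\big).
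\end{equation}
\end{definition}

\begin{lemma}\label{LemmaNatural}
Every $A_\infty$-morphism $f$ satisfies $f_*\iota(x)=\iota(f_1x)$ and $f_*\kappa(x)=\kappa(f_1x)$.
\end{lemma}
\begin{proof}
The first identity holds for the cycles themselves. The two sides of the second are represented by cycles of $F_p$ with the same component of length $p$. Their difference is a cycle of $F_{p-1}$, hence a boundary.
\end{proof}

\begin{definition}\label{DefCyclic}
A cyclic pairing of degree $d$ on $A$ is a linear form $\omega$ on $V\otimes V$, supported on the tensors $a\otimes a'$ with $|a|+|a'|=d$, such that
\begin{equation}\label{EqCyclic}
\omega\circ(1+t)=0\qquad\text{and}\qquad\omega\circ(b_j\otimes1+1\otimes b_j)=0\ \text{ for all }j\geq1.
\end{equation}
A cyclic model of an algebra is a quasi-isomorphic $A_\infty$-algebra with a cyclic pairing which is perfect on cohomology.
\end{definition}

Given the first condition in (\ref{EqCyclic}), the second is the usual cyclic symmetry of the forms $\omega(b_j(a_1,\dots,a_j)\otimes a_{j+1})$. We do not require the model to be minimal, finite-dimensional or strictly unital.

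\begin{proposition}\label{PropStrict}
A cyclic pairing $\omega$ of degree $d\geq1$ defines a linear form $\bar\omega$ on $HC(A)^d$. If $x$ is a cocycle of degree $d$ and the cocycle $\mathbf 1$ represents the unit, then
\begin{equation}
\bar\omega(\iota(x))=\pm\,\omega(\mathbf 1\otimes x),\qquad \bar\omega(\kappa(x))=0.
\end{equation}
\end{proposition}
\begin{proof}
Regard $\omega$ as a linear form on $CC^+(A)$, supported on the words of length two in the column $-1$. The components of $\partial$ which land there are $N=1+t$ from the column $0$ and $-(b_j\otimes1+1\otimes b_j)$ from the column $-1$. By (\ref{EqCyclic}), $\omega$ vanishes on boundaries. Since $CC^+(A)\to CC(A)$ is a quasi-isomorphism, we obtain $\bar\omega$.

Choose $z\in A$ with $x=\pm b_2(\mathbf 1\otimes x)+b_1z$. Then $xe_0+(\pm\mathbf 1\otimes x+z)e_{-1}$ is a cycle of $CC^+(A)$ which lifts $xe_0$. This gives the first formula.

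The cycle defining $\kappa(x)$ is already a cycle of $CP(A)$. By Lemma \ref{LemmaSection}, it lies in the columns $\geq(p-1)(d-1)\geq0$. Hence $\omega$ vanishes on it.
\end{proof}

\subsection{Flow Graphs with Rotational Symmetry}\label{SubSecFlow}

We first recall the Steenrod operations (\cite{StEp}, \cite{Ma}). For $x\in H^n(X;\F_p)$, let $x^{[p]}\in H^{pn}(E\Z/p\times_{\Z/p}X^p;\F_p)$ be the equivariant external power. Its restriction to the diagonal is
\begin{equation}\label{EqSteenrod}
\Delta^*x^{[p]}=\sum_j w_j\times D_j(x),
\end{equation}
where $w_j$ is the standard generator of $H^j(B\Z/p;\F_p)$ and $D_j(x)$ has degree $pn-j$. The operation $D_{(p-1)n}$ preserves the degree $n$. Since $H^n(K(\F_p,n);\F_p)=\F_p$, it is multiplication by a constant $c_n\in\F_p$. This constant can be computed on any one manifold.

Let $\Gamma$ be the ribbon tree with one internal vertex and $p$ edges. Its automorphism group is $\Z/p$. Let $E$ be a sphere of odd dimension greater than $pn$ with a free linear action of $\Z/p$, and let $L=E/(\Z/p)$. The space $L$ is a finite-dimensional approximation to the moduli space at the point $\Gamma$.

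Let $M=S^n$ and fix a chart $\R^n\subset M$ with origin $m$. We regard a vector of $\R^n$ as a vector field on $M$, by multiplying it with a fixed cutoff function which equals one on the ball of radius two. A {\it vector field datum} is a smooth map
\[
\mathbf v=(v_1,\dots,v_p)\colon E\to(\R^n)^p,\qquad |v_i|<1,
\]
which is equivariant for the cyclic permutation of the edges. Let $\phi_i(e,\cdot)$ be the time-one flow of $v_i(e)$. The space of flow graphs whose $p$ edges all end at $m$ is
\begin{equation}
\mathcal M_{\Gamma,\mathbf v}=\{(e,y)\in E\times M:\ \phi_i(e,y)=m\text{ for all }i\}\big/(\Z/p)\ \subset\ L\times M.
\end{equation}

\begin{proposition}\label{PropCount}
For generic $\mathbf v$, the space $\mathcal M_{\Gamma,\mathbf v}$ is a closed manifold. Its projection to $L$ is Poincar\'e dual to $\pm c_nw_{(p-1)n}$, and this class is non-zero. In particular, $c_n\neq0$ for every $n\geq1$.
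\end{proposition}
\begin{proof}
The equation $\phi_i(e,y)=m$ holds exactly when $y=-v_i(e)$. Thus forgetting $y$ identifies $\mathcal M_{\Gamma,\mathbf v}$ with the subset of $L$ where $v_1=\dots=v_p$. This is the zero set of the section defined by $\mathbf v$ of the bundle
\[
E\times_{\Z/p}\big((\R^p/\R)\otimes\R^n\big)\to L.
\]
As the action on $E$ is free, the section is transverse for generic $\mathbf v$. Its zero set is then dual to the Euler class of the bundle.

For $p=2$, this Euler class is $w_1^n$. For odd $p$, the representation $\R^p/\R$ is the sum of the complex characters of weights $1,\dots,(p-1)/2$, and the Euler class is $\pm(\frac{p-1}{2})!^{\,n}\,w_2^{n(p-1)/2}$. In both cases it is non-zero.

Now let $x\in H^n(M;\F_p)$ be dual to $m$. Then $x^{[p]}$ is dual to the submanifold $L\times\{(m,\dots,m)\}$ of $E\times_{\Z/p}M^p$. The map
\[
(e,y)\mapsto(e,\phi_1(e,y),\dots,\phi_p(e,y))
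\]
is equivariant. By shrinking the flow time, it is equivariantly homotopic to the diagonal. For $\mathbf v$ as above it is transverse to the submanifold, and the preimage is $\mathcal M_{\Gamma,\mathbf v}$. Hence $\mathcal M_{\Gamma,\mathbf v}$ is dual to $\Delta^*x^{[p]}$ in $L\times M$. Projecting to $L$ corresponds to integrating (\ref{EqSteenrod}) over $M$, which gives $\pm c_nw_{(p-1)n}$.
\end{proof}

To apply this count to $\kappa$, we pass to the chain level. For a simplicial set $X$, let $\mathcal N(\ell)_j$, $j\geq0$, be the space of operations $C^*(X)^{\otimes\ell}\to C^*(X)$ of degree $-j$ which are dual to natural maps $C_*(X;\F_p)\to C_*(X;\F_p)^{\otimes\ell}$. For $j=0$ we admit only chain maps. The complexes $\mathcal N(\ell)$ form the connective Eilenberg--Zilber operad. By acyclic models, evaluation at the one-point space is a quasi-isomorphism $\mathcal N(\ell)\to\F_p$.

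The operations $D_j$ have the following description (\cite{Ma}). Let $W$ be the standard $2$-periodic free resolution over $\F_p[\Z/p]$, with generators $\epsilon_j$, $j\geq 0$. Let $\vartheta\colon W\to\mathcal N(p)$ be an equivariant chain map, and let $\lambda\in\F_p$ be the value of $\vartheta(\epsilon_0)$ at the point. Then, for every cocycle $x$, the class of $\vartheta(\epsilon_j)(x^{\otimes p})$ depends only on the class of $x$. It equals $\pm\lambda D_j[x]$ when $[x]$ is defined over $\F_p$.

\begin{lemma}\label{LemmaTheta}
Let $A=C^*(X;K)$. There is a natural chain map $\theta\colon CC(A)\to A$ with $\theta(ae_0)=a$ for $a\in A$, whose restriction $\theta_{\ell,c}$ to the words of length $\ell$ in the column $c$ lies in $\mathcal N(\ell)_{\ell+c-1}$.
\end{lemma}
\begin{proof}
We use induction on $\ell+c$, starting with $\theta_{1,0}=\mathrm{id}$. The chain map condition prescribes the boundary of $\theta_{\ell,c}$ in terms of $\theta_{\ell-1,c}$, $\theta_{\ell,c-1}$, cup products and permutations. The prescribed element is a cycle of $\mathcal N(\ell)_{\ell+c-2}$, since $\partial^2=0$. It is therefore a boundary if $\ell+c>2$. For $(\ell,c)=(1,1)$ it is zero. For $(\ell,c)=(2,0)$ it is the graded commutator, which vanishes at the point and so is again a boundary.
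\end{proof}

\begin{proposition}\label{PropFrob}
For $n\geq1$ there is $\gamma_n\in\F_p^\times$ with the following property. If $x\in C^n(X;K)$ is a cocycle whose class is defined over $\F_p$, then
\begin{equation}
\theta(\iota(x))=[x],\qquad\theta(\kappa(x))=\gamma_n[x].
\end{equation}
The same holds for the cochains of a profinite group.
\end{proposition}
\begin{proof}
The first formula is clear. For the second, extend $\theta$ by zero to the negative columns of $CP(A)$ and consider the chain map $\theta s$ from the row $p$ to $A$.

The section $s$ is built from permutations and cup products. It sends a word in the column $c$ to a sum of words of length $p-i$ in the column $c+i$, where $0\leq i<p$. Hence $\theta s$ vanishes on the columns $c<1-p$, and on the column $c\geq1-p$ it is an element of $\mathcal N(p)_{c+p-1}$.

The row $p$, taken modulo the columns $c<1-p$, is isomorphic to $W\otimes_{\Z/p}A^{\otimes p}$. Up to signs, $e_c$ corresponds to $\epsilon_{c+p-1}$. So $\theta s$ defines an equivariant chain map $\vartheta\colon W\to\mathcal N(p)$. The column $c=(p-1)(n-1)$ corresponds to $j=(p-1)n$, and therefore
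\[
\theta(\kappa(x))=\pm\lambda D_{(p-1)n}[x]=\pm\lambda c_n[x].
\]
By Proposition \ref{PropCount}, it remains to show that $\lambda\neq0$.

Let $X$ be a point, so that $A=K$. Put $u_\ell=1^{\otimes\ell}e_{1-\ell}$ and $u'_\ell=1^{\otimes\ell}e_{-\ell}$ for $\ell\geq1$, and put $u'_0=0$. The operator $t$ acts on $1^{\otimes\ell}$ by $(-1)^{\ell-1}$. From the definitions of $b$ and $b'$ we find
\[
\partial u_\ell=\pm u'_{\ell-1}+\beta_\ell u'_\ell,\qquad \beta_\ell=\begin{cases}\ell,&\ell\text{ odd},\\ 2,&\ell\text{ even}.\end{cases}
\]
As $\beta_p=0$ in $K$, the element $s(u_p)=\sum_{\ell\leq p}a_\ell u_\ell$ is a cycle, with $a_p=1$. This means that $\beta_\ell a_\ell=\pm a_{\ell+1}$ for $1\leq\ell<p$, and so $a_1\neq0$. The elements $u_\ell$ with $\ell\geq2$ lie in negative columns. Hence $\lambda=\pm\theta(s(u_p))=\pm a_1\neq0$.

The cochain algebra of a profinite group is the filtered colimit of the cochain algebras of the nerves of its finite quotients. The last claim thus follows by naturality.
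\end{proof}

\section{The Obstruction}

This Section contains the computation of the top cyclic homology of a pro-$p$ group and the proofs of the results stated in the Introduction.

\subsection{Cyclic Homology of Pro-$p$ Groups}\label{SubSecGroups}

Let $G$ be a pro-$p$ group and $A=C^*(G;K)$. For a profinite space $Y$, let $\mathcal C(Y)$ be the space of locally constant functions $Y\to K$. Write $C=\mathcal C(G)$, and let $\bar C\subset C$ consist of the functions vanishing at $1$. The group $G$ acts on $C=K\oplus\bar C$ by conjugation. The next Lemma is well known, and we include the argument.

\begin{lemma}\label{LemmaHH}
There is an isomorphism $HH(A)^j\simeq H^j(G;C)$, under which the classes of the cycles $xe_0$ form the summand $H^j(G;K)$.
\end{lemma}
\begin{proof}
The multiplication of $G$ makes $C$ a coalgebra. It is conilpotent, because $G$ is a pro-$p$ group. The algebra $A$ of normalized inhomogeneous cochains is the tensor algebra on $\bar C[-1]$, namely the cobar construction of $C$.

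The kernel of the multiplication map $A\otimes A\to A$ of this tensor algebra is $A\otimes\bar C[-1]\otimes A$. Consequently, the two-sided twisted tensor product $A\otimes C\otimes A$ is a resolution of the bimodule $A$. The conilpotent filtration of $C$ filters this resolution with free quotients, so it can be used to compute Hochschild homology.

The resulting complex $C\otimes A$ consists of the normalized Hochschild cochains of $G$ with values in the bimodule $C$. The usual change of variables identifies it with $C^*(G;C)$ for the conjugation action. The subcomplex $1\otimes A$ corresponds to $C^*(G;K)$.
\end{proof}

\begin{lemma}\label{LemmaCentralizers}
Under the hypothesis of Theorem \ref{ThMain}, $H^d(G;\bar C)=0$.
\end{lemma}
\begin{proof}
The module $\bar C$ is the union of the modules $\mathcal C(Y)$, where $Y=G\setminus U$ and $U$ is an open normal subgroup. Fix $\xi\in H^d(G;\mathcal C(Y))$.

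The conjugacy class $O$ of a point $y\in Y$ is the quotient of $G$ by the centralizer $Z(y)$. By Shapiro's lemma, $H^d(G;\mathcal C(O))=H^d(Z(y);K)=0$. Now $\mathcal C(O)$ is the colimit of the modules $\mathcal C(Y')$ over the invariant open and closed neighbourhoods $Y'$ of $O$ in $Y$. Hence $\xi$ restricts to zero on one of them.

By compactness, $Y$ is a finite disjoint union of invariant open and closed sets on each of which $\xi$ vanishes. So $\xi=0$.
\end{proof}

\begin{proposition}\label{PropRigid}
Assume the hypothesis of Theorem \ref{ThMain}. Let $x\in A$ be a cocycle of degree $d$ whose class is non-zero and defined over $\F_p$. Then
\begin{equation}\label{EqMain}
\kappa(x)=\gamma_d\,\iota(x)\neq0\qquad\text{in }HC(A)^d.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{LemmaHH}, $HH(A)^j=0$ for $j>d$. The cohomology of the column $2i$ in degree $d$ is $HH(A)^{d+2i}$, and the odd columns are acyclic. Filtering by columns, we see that the quotient of $CC(A)$ by the column $0$ has no cohomology in degree $d$. Hence $HH(A)^d\to HC(A)^d$ is onto.

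By Lemmas \ref{LemmaHH} and \ref{LemmaCentralizers}, it follows that $\iota\colon H^d(A)\to HC(A)^d$ is onto. As $\theta\iota$ is the identity, $\theta$ is injective on $HC(A)^d$. Now apply Proposition \ref{PropFrob}.
\end{proof}

\subsection{Proof of Theorem \ref{ThMain}}

Let $f\colon B\to A$ be an $A_\infty$-quasi-isomorphism. Since $G$ is a pro-$p$ group of dimension $d$, we have $H^d(G;\F_p)\neq0$. Choose a cocycle $x\in B$ of degree $d$ such that $[f_1x]$ is non-zero and defined over $\F_p$. By Lemma \ref{LemmaNatural}, the relation (\ref{EqMain}) holds in $HC(B)^d$.

Suppose that $A$ is formal. Then we may take for $B$ the graded algebra $H^*(G;K)$, with $b_j=0$ for $j\neq2$. Give the element $(a_1\otimes\dots\otimes a_\ell)e_c$ the weight $|a_1|+\dots+|a_\ell|$. The operators $\partial$ and $s$ preserve the weight, so $HC(B)^d$ is the direct sum of its homogeneous parts. The class $\iota(x)$ has weight $d$, while $\kappa(x)$ has weight $pd$. This contradicts (\ref{EqMain}) and proves the first part.

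Suppose that $B$ is a cyclic model with pairing $\omega$. The cohomology of $B$ lies in degrees $0$ to $d$ and is non-zero in both extreme degrees, so $\omega$ has degree $d$. Since $H^0(B)=K$ and $\omega$ is perfect on cohomology, $\omega(\mathbf 1\otimes x)\neq0$. But Proposition \ref{PropStrict} and (\ref{EqMain}) give
\[
0=\bar\omega(\kappa(x))=\gamma_d\,\bar\omega(\iota(x))=\pm\gamma_d\,\omega(\mathbf 1\otimes x).
\]
This contradiction proves the second part. \qed

\begin{proof}[Proof of Corollary \ref{CorMain}]
We use the basic properties of Poincar\'e duality groups from \cite{Se}, Chapter I, \S4.

1. Let $G$ be such a group, of dimension $d$. For open subgroups $U'\subsetneq U$, corestriction is an isomorphism on $H^d(\,\cdot\,;\F_p)$. Its composition with restriction is multiplication by the index, so restriction is zero. It follows that a closed subgroup of infinite index has vanishing $H^d(\,\cdot\,;\F_p)$, and hence dimension less than $d$. This applies to the centralizers, and Theorem \ref{ThMain} gives the claim.

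2. A Demushkin group $G$ of rank $r\geq3$ is a Poincar\'e duality group of dimension two, and so it is torsion-free. An open subgroup $U$ of index $k$ is a one-relator group of rank $k(r-2)+2\geq3$. Therefore $U^{ab}\otimes\Q_p$ has dimension at least two.

Suppose that some $g\neq1$ has an open centralizer $U$. Choose $u\in U$ whose image in $U^{ab}\otimes\Q_p$ is not a multiple of the image of $g$. The closed subgroup generated by $g$ and $u$ is abelian, torsion-free and not procyclic, so it is $\Z_p^2$. It has dimension two and is therefore open. This contradicts the formula for the rank, and so the first part applies.

3. The pro-$p$ completion $\Pi$ of $\pi_1(\Sigma)$ is a Demushkin group of rank at least four. It is classical that $H^*(\Pi;\F_p)\to H^*(\Sigma;\F_p)$ is an isomorphism. Thus $C^*(\Sigma;K)$ is quasi-isomorphic to $C^*(\Pi;K)$.

4. The automorphism of $\Pi$ induced by the diffeomorphism is trivial on the Frattini quotient, so it extends to an action of $\Z_p$. The group $G=\Pi\rtimes\Z_p$ is a Poincar\'e duality group of dimension three. Comparison of the Wang sequences shows that $C^*(G;K)$ is quasi-isomorphic to the cochains of the mapping torus.

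An element of $G$ with an open centralizer acts trivially on $\Pi^{ab}\otimes\Q_p$. The kernel of the action of $\Z_p$ on this space is a closed subgroup of infinite index, hence is zero. So the element lies in $\Pi$, and it is trivial by the proof of the second part.
\end{proof}

Spheres and tori are formal, and so they do have cyclic models. A weaker form of the obstruction nevertheless holds for every closed oriented manifold $M$ of dimension $d$. The linear form $\int_M\theta$ on $HC(C^*(M;K))^d$ is the Calabi--Yau structure given by the fundamental class of the constant loops.

\begin{proposition}\label{PropAll}
Let $M$ be a closed connected oriented manifold of dimension $d\geq1$. There is no cyclic model $f\colon B\to C^*(M;K)$ whose form $\bar\omega$ equals $\int_M\theta f_*$.
\end{proposition}
\begin{proof}
Let $x\in B$ be a cocycle with $\int_Mf_1x=1$. Then $\bar\omega(\kappa(x))=0$ by Proposition \ref{PropStrict}, while $\int_M\theta f_*\kappa(x)=\gamma_d\neq0$ by Lemma \ref{LemmaNatural} and Proposition \ref{PropFrob}.
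\end{proof}

\subsection{Configuration Spaces of the Plane}

We now prove Theorem \ref{ThConf}. Pure braid groups have large centralizers, so Theorem \ref{ThMain} does not apply to them. We show instead that formality would make the additive and the multiplicative formal groups isomorphic. The argument is a two-sided version of the tangent cone theorem for cohomology jump loci (\cite{DPS}).

The space $\mathrm{Conf}_4(\C)$ is a homotopy retract of $\mathrm{Conf}_n(\C)$, and a retract of a formal algebra is formal. So we may assume $n=4$. The space is then aspherical, and its fundamental group $\pi$ has standard generators $g_{ij}$, $1\leq i<j\leq4$. Put $H=H^*(\pi;K)$.

We write an element of $H^1$ as $a=(a_{ij})$, where $a_{ij}=a_{ji}=a(g_{ij})$, and we put $a_{ijk}=a_{ij}+a_{ik}+a_{jk}$. By Arnold's description (\cite{Ar}), $H$ is a quotient of the exterior algebra on $H^1$. Moreover, $aa'=0$ implies
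\begin{equation}\label{EqArnold}
a_{ij}a'_{kl}=a_{kl}a'_{ij},\qquad a_{ij}a'_{ijk}=a_{ijk}a'_{ij}
\end{equation}
for distinct $i,j,k,l$.

\begin{lemma}\label{LemmaResonance}
Let $a,a'\in H^1$ be linearly independent over an extension field of $K$, with $aa'=0$. Suppose that $a_{12},a_{13},a_{23},a_{124},a_{134},a_{234}$ are non-zero. Then $a_{14}=a_{24}=a_{34}=a_{123}=0$.
\end{lemma}
\begin{proof}
The vectors $v_{ij}=(a_{ij},a'_{ij})$ span a plane. Put $v_{ijk}=(a_{ijk},a'_{ijk})$. For $i<j\leq3$ we have $v_{ij4}\neq0$ and $v_{ij}\neq0$, so by (\ref{EqArnold}) the vectors $v_{i4}$ and $v_{j4}$ are multiples of $v_{ij}$.

Suppose that $v_{14}\neq0$. Then $v_{12}$ and $v_{13}$ are multiples of $v_{14}$, and hence so are $v_{24}$ and $v_{34}$. By the first equation in (\ref{EqArnold}), so is $v_{23}$. This is impossible, since the $v_{ij}$ span a plane. Thus $v_{14}=0$, and likewise $v_{24}=v_{34}=0$.

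The vectors $v_{12},v_{13},v_{23}$ now span the plane, and each of them is linearly dependent with $v_{123}$. Hence $v_{123}=0$.
\end{proof}

Suppose that $\pi$ is formal, and let $f\colon H\to C^*(\pi;K)$ be an $A_\infty$-quasi-isomorphism which induces the identity. Let $R$ be a power series ring over $K$ in finitely many variables, with maximal ideal $\mathfrak m$.

Every $a\in H^1\otimes\mathfrak m$ satisfies $a^2=0$. With the usual signs, $\alpha=\sum_jf_j(a,\dots,a)$ therefore solves the Maurer--Cartan equation. Equivalently, $\chi=1+\alpha$ is a character $\pi\to1+\mathfrak m$. Its values $\chi_{ij}=\chi(g_{ij})$ are power series in $a$ of the form $1+a_{ij}+\cdots$. Inverting them, we obtain power series over $K$ in the variables $\chi_{ij}-1$,
\begin{equation}
a_{ij}=\Phi_{ij}(\chi)=(\chi_{ij}-1)+\text{terms of higher order}.
\end{equation}

Let $\chi$ and $\chi'$ correspond to $a$ and $a'$. The formula $y\mapsto\sum f_j(a,\dots,a,y,a',\dots,a')$ defines a chain map
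\begin{equation}\label{EqTwisted}
\big(H\otimes R,\ (a-a')\,\cdot\,\big)\longrightarrow C^*(\pi;R_{\chi/\chi'}).
\end{equation}
Here we have identified the cochains twisted by $\chi$ on the left and by $\chi'$ on the right with the cochains with coefficients in the character $\chi/\chi'$. Modulo $\mathfrak m$, the map (\ref{EqTwisted}) is $f_1$. It is therefore a quasi-isomorphism modulo every power of $\mathfrak m$, and hence a quasi-isomorphism.

For a triple $i,j,k$, let $T_{ijk}$ be the formal group of characters $\sigma$ with $\sigma_{ij}\sigma_{ik}\sigma_{jk}=1$ and with the other three values equal to $1$.

\begin{lemma}\label{LemmaInvariance}
Let $\{i,j,k,l\}=\{1,2,3,4\}$. The series $\Phi_{il}$, $\Phi_{jl}$, $\Phi_{kl}$ and $\Phi_{ij}+\Phi_{ik}+\Phi_{jk}$ are invariant under multiplication by $T_{ijk}$.
\end{lemma}
\begin{proof}
By symmetry we may take $l=4$. Let $R$ be the power series ring in the six variables $\chi_{ij}-1$ and in two further variables $u,u'$. Define $\sigma\in T_{123}$ by $\sigma_{12}=1+u$ and $\sigma_{13}=1+u'$.

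The character $\sigma$ factors through the free group $F$ of rank two obtained from $\pi$ by forgetting the fourth point and dividing by the centre. The $R$-module $H^1(F;R_\sigma)$ has rank one, and it injects into $H^1(\pi;R_\sigma)$ by inflation.

Put $a=\Phi(\chi\sigma)-\Phi(\chi)$. By (\ref{EqTwisted}), multiplication by $a$ has non-zero first cohomology over the fraction field of $R$. So there is an element $a'$, linearly independent of $a$, with $aa'=0$.

The linear terms of $a_{12},a_{13},a_{23}$ are $u$, $u'$ and $-u-u'$, and those of $a_{14},a_{24},a_{34}$ are zero. Hence Lemma \ref{LemmaResonance} applies and gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThConf}]
We restrict the series $\Phi_{ij}$ to $T_{123}$. A character in $T_{123}$ with $\chi_{12}=1$ has $(\chi_{13},\chi_{23})=(y,y^{-1})$ for some $y$. It is the product of the element of $T_{134}$ with $(\sigma_{13},\sigma_{14},\sigma_{34})=(y,1,y^{-1})$ and the element of $T_{234}$ with $(\sigma_{23},\sigma_{24},\sigma_{34})=(y^{-1},1,y)$.

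By Lemma \ref{LemmaInvariance}, $\Phi_{12}$ is invariant under both of these elements. So on $T_{123}$ we have $\Phi_{12}(\chi)=\varphi_{12}(\chi_{12})$, for a power series $\varphi_{12}(1+u)=u+\cdots$. The same holds for $\Phi_{13}$ and $\Phi_{23}$.

The sum of the three series is invariant under $T_{123}$ and vanishes at $\chi=1$. Thus
\[
\varphi_{12}(y)+\varphi_{13}(z)+\varphi_{23}\big((yz)^{-1}\big)=0.
\]
Setting $z=1$ and then $y=1$, we find $\varphi_{12}(y)=\varphi_{13}(y)=-\varphi_{23}(y^{-1})$. Call this series $\varphi(y)$. It satisfies $\varphi(yz)=\varphi(y)+\varphi(z)$, and so
\[
0=p\,\varphi(1+u)=\varphi\big((1+u)^p\big)=\varphi(1+u^p)=u^p+\cdots.
\]
This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{1000}
\bibitem[Ab-11]{Ab} M. Abouzaid, {\it A Topological Model for the Fukaya Categories of Plumbings}, J. Differential Geom. {\bf 87} (2011), 1-80.
\bibitem[Ar-69]{Ar} V. I. Arnold, {\it The Cohomology Ring of the Colored Braid Group}, Mat. Zametki {\bf 5} (1969), 227-231.
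\bibitem[BeCoh-94]{BeCo} M. Betz, R. L. Cohen, {\it Graph Moduli Spaces and Cohomology Operations}, Turkish J. Math. {\bf 18} (1994), 23-41.
\bibitem[CiHo-22]{CiHo} J. Cirici, G. Horel, {\it \'Etale Cohomology, Purity and Formality with Torsion Coefficients}, J. Topol. {\bf 15} (2022), 2270-2297.
\bibitem[CohNor-12]{CoNo} R. L. Cohen, P. Norbury, {\it Morse Field Theory}, Asian J. Math. {\bf 16} (2012), 661-711.
\bibitem[DGMS-75]{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, {\it Real Homotopy Theory of K\"ahler Manifolds}, Invent. Math. {\bf 29} (1975), 245-274.
\bibitem[DiPaSu-09]{DPS} A. Dimca, S. Papadima, A. Suciu, {\it Topology and Geometry of Cohomology Jump Loci}, Duke Math. J. {\bf 148} (2009), 405-457.
\bibitem[Ek-86]{Ek} T. Ekedahl, {\it Two Examples of Smooth Projective Varieties with Non-Zero Massey Products}, Lecture Notes in Math. 1183, Springer, 1986, 128-132.
\bibitem[Fr-13]{Fr} V. Fromm, {\it Morse Homotopy and Homological Conformal Field Theory}, preprint (2013), arXiv:1305.0428.
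\bibitem[Fu-97]{Fu1} K. Fukaya, {\it Morse Homotopy and its Quantization}, Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. 2.1, 1997, 409-440.
\bibitem[Fu-10]{Fu2} K. Fukaya, {\it Cyclic Symmetry and Adic Convergence in Lagrangian Floer Theory}, Kyoto J. Math. {\bf 50} (2010), 521-590.
\bibitem[GeJo-90]{GeJo} E. Getzler, J. D. S. Jones, {\it $A_\infty$-Algebras and the Cyclic Bar Complex}, Illinois J. Math. {\bf 34} (1990), 256-283.
\bibitem[Jo-87]{Jo} J. D. S. Jones, {\it Cyclic Homology and Equivariant Homology}, Invent. Math. {\bf 87} (1987), 403-423.
\bibitem[Ka-18]{Ka} D. Kaledin, {\it Co-Periodic Cyclic Homology}, Adv. Math. {\bf 334} (2018), 81-150.
\bibitem[Ko-94]{Ko} M. Kontsevich, {\it Feynman Diagrams and Low-Dimensional Topology}, First European Congress of Mathematics, Vol. II, Progr. Math. 120, Birkh\"auser, 1994, 97-121.
\bibitem[KoSo-09]{KoSo} M. Kontsevich, Y. Soibelman, {\it Notes on $A_\infty$-Algebras, $A_\infty$-Categories and Non-Commutative Geometry}, Lecture Notes in Phys. 757, Springer, 2009, 153-219.
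\bibitem[LaSt-08]{LaSt} P. Lambrechts, D. Stanley, {\it Poincar\'e Duality and Commutative Differential Graded Algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008), 497-511.
\bibitem[Ma-70]{Ma} J. P. May, {\it A General Algebraic Approach to Steenrod Operations}, Lecture Notes in Math. 168, Springer, 1970, 153-231.
\bibitem[Me-09]{Me} L. Menichi, {\it String Topology for Spheres}, Comment. Math. Helv. {\bf 84} (2009), 135-157.
\bibitem[PaQu]{PaQu} A. P\'al, G. Quick, {\it $A_3$-Formality for Demushkin Groups at Odd Primes}, preprint.
\bibitem[Po-17]{Po} L. Positselski, {\it Koszulity of Cohomology $=$ $K(\pi,1)$-ness $+$ Quasi-Formality}, J. Algebra {\bf 483} (2017), 188-229.
\bibitem[Qu-88]{Qu} D. Quillen, {\it Algebra Cochains and Cyclic Cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 68} (1988), 139-174.
\bibitem[Sa-20]{Sa} P. Salvatore, {\it Non-Formality of Planar Configuration Spaces in Characteristic 2}, Int. Math. Res. Not. (2020), no. 10, 3100-3129.
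\bibitem[Se-97]{Se} J.-P. Serre, {\it Galois Cohomology}, Springer, 1997.
\bibitem[StEp-62]{StEp} N. E. Steenrod, D. B. A. Epstein, {\it Cohomology Operations}, Ann. of Math. Stud. 50, Princeton University Press, 1962.
\end{thebibliography}
\end{document}
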